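# On the categorification of small quantum groups at all roots of unity

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

The $N$-complexes of Kapranov [1] are graded modules over $k[x]/(x^N)$, and their homotopy category is the singularity category of the function $x^N$. This suggests passing to several variables, with $x_1^N+\dots+x_m^N$ in place of $x^N$. The language for doing so is due to Eisenbud [2].

Throughout, $k$ is a field of characteristic $0$ and $\zeta\in\mathbf C$ is a root of unity of arbitrary order $n$.

**Definition 0.1.** *Let $A$ be a $\mathbf Z$-graded $k$-algebra and $W$ a central element whose homogeneous components have degrees divisible by $n$. A factorization of $W$ is a $\mathbf Z/n$-graded $A$-module $X=X_{ev}\oplus X_{od}$ with an odd endomorphism $\delta$ of degree $0$ such that $\delta^2=W$. It is a matrix factorization if $X$ is projective. The homotopy category of matrix factorizations is denoted $MF(A,W)$.*

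We take for $A$ the Khovanov–Lauda–Rouquier (KLR) algebras [3,4]. Let $\mathfrak g$ be a complex semisimple Lie algebra with simple roots $\alpha_i$, $i\in I$. Put $d_\alpha=\alpha\cdot\alpha/2$, normalized to be $1$ on the short roots of each simple factor. Let $\ell_\alpha$ be the order of $\zeta^{2d_\alpha}$, and write $d_i,\ell_i$ when $\alpha=\alpha_i$. The KLR algebra $R_\nu$ of weight $\nu$ has idempotents $1_{\mathbf i}$, dots $x_r$ and crossings $\tau_r$. Our potential is
$$W=\sum_{i\in I}c_i\pi_i,\qquad \pi_i=\sum_{\mathbf i}\ \sum_{r:\,i_r=i}x_r^{\ell_i}1_{\mathbf i}.\tag{0.1}$$
The vector $(c_i)\in k^I$ is required to avoid finitely many hyperplanes, described in §2B. If $\mathfrak g$ is simply laced, one can take all $c_i=1$.

For $\mathfrak{sl}_2$, the algebra $R_m$ is a matrix algebra over the symmetric polynomials $k[e_1,\dots,e_m]$. Newton's formula reads
$$x_1^\ell+\dots+x_m^\ell=\pm\,\ell\, e_\ell+(\text{a polynomial in }e_1,\dots,e_{\ell-1}).\tag{0.2}$$
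So for $m\ge\ell$ the potential has no critical points, and all matrix factorizations are contractible. This is the relation $E^\ell=0$ of the small quantum group. We shall show that the same construction produces the entire small quantum group, for every $\mathfrak g$ and every $\zeta$.

We first fix the integral forms. Let $\mathbf f$ be Lusztig's divided power form, over $\mathbf Z[q^{\pm1}]$, of the positive half of $U_q(\mathfrak g)$, and let $\dot{\mathbf U}$ be the integral modified quantum group [5]. A convex order on the positive roots gives a PBW basis $r_\lambda=\prod r_\alpha^{(m_\alpha)}$ of $\mathbf f$, indexed by Kostant partitions $\lambda=(m_\alpha)$. The dual basis for Lusztig's form is
$$r_\lambda^*=\prod_\alpha\prod_{j=1}^{m_\alpha}(1-q^{2jd_\alpha})\cdot r_\lambda .\tag{0.3}$$
It spans a subalgebra $\mathbf f^*\subset\mathbf f$, stable under the twisted coproduct.

Put $\Lambda=\mathbf Z[\zeta,1/n]$. A subscript $\mathbf Z[\zeta]$ or $\Lambda$ means extension of scalars with $q\mapsto\zeta$. Let $u^+$ be the image of $\mathbf f^*_{\mathbf Z[\zeta]}$ in $\mathbf f_{\mathbf Z[\zeta]}$. By (0.3) it has a basis formed by the $r^*_\lambda$ with $\lambda$ *restricted*, meaning that $m_\alpha<\ell_\alpha$ for all $\alpha$. Let $\dot u\subset\dot{\mathbf U}_{\mathbf Z[\zeta]}$ be spanned by the $x^+y^-1_\xi$ with $x,y\in u^+$. Over $\mathbf Q(\zeta)$ these are the positive half and the idempotented version of Lusztig's small quantum group [5,6].

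Every simple $\mathbf Z$-graded $R_\nu$-module is killed by $W$, and so is resolved by a matrix factorization (§1). Let $\mathcal C^0_\nu\subset MF(R_\nu,W)$ be the triangulated subcategory generated by these resolutions, and let $\mathcal C_\nu$ be its closure under direct summands. For simply laced $\mathfrak g$, the category $\mathcal C_\nu$ is the idempotent completion of the category of all finite matrix factorizations (Proposition 2.4).

**Theorem 0.2.** *Let $\mathfrak g$ and $\zeta$ be arbitrary.*

*(a) Under induction, $\mathcal C=\bigoplus\mathcal C_\nu$ is a monoidal triangulated category with finite-dimensional Hom spaces. Each $\mathcal C_\nu$ has a semiorthogonal decomposition whose nonzero terms are indexed by the restricted Kostant partitions of $\nu$. In particular, almost all $\mathcal C_\nu$ vanish. For every positive root $\alpha$ there is an object of class $r_\alpha^*$ whose $\ell_\alpha$-th power is the zero object.*

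*(b) The Euler characteristic gives isomorphisms*
$$K_0(\mathcal C^0)_{\mathbf Z[\zeta]}\simeq u^+,\qquad K_0(\mathcal C)_\Lambda\simeq u^+_\Lambda .$$
*Induction corresponds to the product and restriction to the twisted coproduct. The Euler form is given by Lusztig's form and is perfect over $\Lambda$.*

**Theorem 0.3.** *The potential (0.1) extends to the Kac–Moody 2-category of $\mathfrak g$. Its matrix factorizations contain 2-categories $\mathcal U^0\subset\mathcal U$, generated by two copies of $\mathcal C^0$ and $\mathcal C$ respectively. Their Hom categories are triangulated, those of $\mathcal U$ are idempotent complete, and*
$$K_0(\mathcal U^0)_{\mathbf Z[\zeta]}\simeq\dot u,\qquad K_0(\mathcal U)_\Lambda\simeq\dot u_\Lambda$$
*as algebras.*

The Grothendieck groups above are modules over $\mathbf Z[q]/(q^n-1)$. We specialize them at a primitive root, as is done for the Euler characteristic of an $N$-complex in [1], and we do not determine their other components. At the cost of making the Hom spaces infinite-dimensional, the specialization can be built into the categories.

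**Theorem 0.4.** *There are a $k$-linear monoidal triangulated category and a $k$-linear 2-category with triangulated Hom categories, all idempotent complete, whose Grothendieck rings are isomorphic to $u^+_\Lambda$ and $\dot u_\Lambda$ without any extension of scalars.*

Kapranov expected $N$-complexes to bear on quantum groups at roots of unity, and Crane and Frenkel [7] had asked for a categorification of these algebras. The established approach, started by Khovanov [8], uses $p$-complexes in characteristic $p$. At a prime root of unity, Khovanov and Qi [9] categorified the positive half of small quantum $\mathfrak{sl}_2$ and proposed an extension to simply laced types. Elias and Qi [10] treated the whole of $\mathfrak{sl}_2$, and Stephens [11] the positive half of $\mathfrak{sl}_3$. Ellis and Qi [12] reached the fourth root of unity with odd nilHecke algebras.

The problem of working in characteristic $0$ and at orders other than prime powers is posed in the introduction of [9]. The obstacle noted there is that the tensor product of $N$-complexes is not braided. Mirmohades [13] and Laugwitz and Qi [14] categorified cyclotomic ground rings of composite order. We know of no earlier categorification of the quantum group itself that covers all orders, even for $\mathfrak{sl}_2$. Here the obstacle does not arise, because $N$-complexes live on a single strand (Example 1.3) and are not the base category.

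Several ingredients come from elsewhere. Power sum potentials on symmetric polynomials are familiar from Landau–Ginzburg models of Grassmannians [15] and from link homology [16]. We use the standard modules of Kato [17], McNamara [18] and Brundan–Kleshchev–McNamara [19], and Webster's basis theorem [21]. The filtration of §3 is of the kind studied by Brundan [23]. Section 4 is formal and rests on a construction of Ramzi, Sosnilo and Winges [26].

In §1 we collect facts about factorizations. Theorems 0.2, 0.3 and 0.4 are proved in §§2, 3 and 4.

## §1. Factorizations.

The algebra $A$ may be only locally unital, that is, a small graded category. Then $W$ is a natural endomorphism of the identity functor. Modules are right modules and are $\mathbf Z/n$-graded unless called $\mathbf Z$-graded. The shift of grading is $q$.

We write $Hot(M,M')$ for homotopy classes of morphisms of factorizations. The category $MF(A,W)$ is triangulated and has arbitrary direct sums, so its idempotents split. For a set $S$ of objects, $\langle S\rangle$ is the smallest triangulated subcategory containing all $q^jS$, and ${\rm thick}(S)$ is its closure under summands.

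We use the following standard fact. Suppose that thick subcategories $\mathcal T_1,\dots,\mathcal T_r$ of $MF(A,W)$ are semiorthogonal. Then $\langle\mathcal T_1,\dots,\mathcal T_r\rangle$ is thick, and its $K_0$ is $\bigoplus K_0(\mathcal T_j)$. Both statements follow from the functoriality of the decomposition triangles.

*A. Resolutions.*

**Lemma 1.1.** *Consider factorizations whose underlying modules have finite projective dimension.*

*(a) Each such $M$ admits a morphism $\mathbf pM\to M$ from a matrix factorization such that $Hot(X,\mathbf pM)=Hot(X,M)$ for all $X\in MF(A,W)$. The functor $\mathbf p$ takes cones and short exact sequences to exact triangles.*

*(b) If the underlying modules satisfy ${\rm Ext}_A^{>0}(M,M')=0$, then $Hot(\mathbf pM,\mathbf pM')=Hot(M,M')$.*

*Proof:* Let $P$ be a $\mathbf Z/2$-graded projective module. Then $P\oplus P[1]$, with $\delta(a,b)=(Wb,a)$, is a matrix factorization, and any even module map $P\to M$ extends to it. Hence $M$ has a finite resolution $X^\bullet\to M$ by matrix factorizations. Let $\mathbf pM$ be the totalization of $X^\bullet$.

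For projective $X$ the functor ${\rm Hom}_A(X,-)$ is exact. So it takes the totalization of any finite exact sequence of factorizations to an acyclic complex, which gives (a). Under the hypothesis of (b), the resolution stays exact after applying ${\rm Hom}_A(-,M')$. Therefore $Hot(M,M')=Hot(\mathbf pM,M')$. QED.

A module killed by $W$ is regarded as a factorization with $\delta=0$. We say that a matrix factorization is *of Shamash type* (cf. [24], [2, §7]) if $X=\bigoplus_{i=0}^rX_i$, with $X_i$ of parity $i$, and
$$\delta=\sum_{j\geq0}\delta_j,\qquad\delta_j(X_i)\subset X_{i+2j-1}.\tag{1.1}$$
Then $\delta_0^2=0$, and the homology modules $H_i$ of $\delta_0$ are killed by $W$.

**Lemma 1.2.** *Let $A$ have finite global dimension.*

*(a) A finite projective resolution $(X,\delta_0)$ of a module killed by $W$ extends to a factorization of Shamash type.*

*(b) A factorization $X$ of Shamash type has a finite filtration whose quotients are the $H_i[i]$ and contractible factorizations. Hence $X\in\langle\mathbf pH_0,\dots,\mathbf pH_r\rangle$, and $X\simeq\mathbf pH_0$ if the other $H_i$ vanish.*

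*Proof:* (a) Let $\delta_1$ be a null-homotopy of $W$. Suppose $\delta_1,\dots,\delta_{j-1}$ have been found, with $j\ge2$. Then $\sum_{0<a<j}\delta_a\delta_{j-a}$ is a chain endomorphism of the resolution which raises homological degree. It is therefore null-homotopic, and we let $-\delta_j$ be a homotopy.

(b) Let $Z_i\subset X_i$ be the kernel of $\delta_0$. The submodules $Z_i\oplus X_{>i}$ are stable under $\delta$, and the successive quotients are $Z_i\oplus X_{i+1}/Z_{i+1}$. Such a quotient contains the subfactorization $\delta_0(X_{i+1})\oplus X_{i+1}/Z_{i+1}$, with quotient $H_i[i]$. The subfactorization is contractible, since one component of its differential is invertible. QED.

*B. The Euler characteristic.*

Assume that the graded Hom spaces of $A$ are bounded below and finite-dimensional in each degree. Let $K_0(A)$ be the Grothendieck group of finitely generated $\mathbf Z$-graded projective modules. It is free over $\mathbf Z[q^{\pm1}]$ on the projective covers $P_L$ of the simple $\mathbf Z$-graded modules $L$, taken up to shift.

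Call a matrix factorization *finite* if $X_{ev}$ and $X_{od}$ come from such projective modules. The differential need not be $\mathbf Z$-homogeneous. Put
$$\chi(X)=[X_{ev}]-[X_{od}]\in K_0(A)/(q^n-1).\tag{1.2}$$
The coefficient of $q^j[P_L]$ is the Euler characteristic, over ${\rm End}(L)$, of the complex ${\rm Hom}_A(X,q^jL)$. So $\chi$ is homotopy invariant and additive on triangles, and it extends to summands of finite factorizations.

If $M$ is killed by $W$ and has a finite resolution by finitely generated $\mathbf Z$-graded projectives, then $\chi(\mathbf pM)$ is the class $[M]$ of that resolution, by Lemma 1.2.

**Example 1.3.** Let $A=k[x]$ with $\deg x=2$, and let $W=x^N$, where $N$ is the order of $\zeta^2$. A finite-dimensional module $C$ killed by $W$ is a periodic $N$-complex, or a pair of them if $n$ is even. The functor $\mathbf p$ identifies their homotopy category with $\mathcal C_{\alpha}$ for $\mathfrak{sl}_2$. At $q=\zeta$ we have $\chi(\mathbf pC)=(1-\zeta^2)\sum_j\zeta^j\dim C_j$. Up to the first factor, this is the $q$-Euler characteristic of [1].

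*C. Polynomial rings.*

Let $B=k[y_1,\dots,y_m]$ with $\deg y_j>0$, let $\mathfrak m=(y_1,\dots,y_m)$, and let $W=\sum y_jw_j\in\mathfrak m$. The Koszul factorization
$$G=B\otimes{\textstyle\bigwedge}(\theta_1,\dots,\theta_m),\qquad\delta=\sum_j\,(y_j\,\partial/\partial\theta_j+w_j\theta_j)\tag{1.3}$$
is of Shamash type. By Lemma 1.2(b), the kernel of $G\to k$ has a finite filtration with contractible quotients.

Let $\Pi$ be another polynomial ring on generators of positive degree, possibly infinitely many. It will be $k$ in §2 and a ring of bubbles in §3. Put $\mathcal K={\rm thick}(G\otimes\Pi)\subset MF(B\otimes\Pi,W)$.

**Lemma 1.4.** *(a) If $W\notin\mathfrak m^2$, then $\mathcal K=0$.*

*(b) If $\zeta^{\deg y_j}\ne1$ for all $j$, then $K_0(\mathcal K)_\Lambda$ is generated by $[G\otimes\Pi]$.*

*Proof:* (a) The elements $y_j=[\delta,\theta_j]$ and $w_j=[\delta,\partial/\partial\theta_j]$ are null-homotopic on $G$. They generate the unit ideal, because some $w_j$ has a nonzero constant term.

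(b) We first show that ${\rm thick}(\Pi)=\langle\Pi\rangle$ in $MF(\Pi,0)$. An object of ${\rm thick}(\Pi)$ is given by a finite free complex and a homotopy idempotent. These data involve finitely many variables, so we may assume $\Pi$ finitely generated.

The homology of such an object $C$ is finitely generated. Map a finite free module with zero differential to $C$, surjectively on homology. Passing to the cone replaces the homology by its syzygy. So we may assume that $H(C)$ is projective. Then there is a quasi-isomorphism $H(C)\to C$. Its cone is an acyclic complex of projectives over a ring of finite global dimension, hence is contractible. Finally, $H(C)$ is stably free as a $\mathbf Z/n$-graded module, by homotopy invariance of equivariant K-theory [25]. This proves the claim.

The rest is the usual localization argument. Let $F\in\mathcal K$. Tensoring $F$ with the ordinary Koszul complex of $y_1,\dots,y_m$ gives a resolution of $F/\mathfrak mF$. Therefore, in $K_0(\mathcal K)$,
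$$\prod_j(1-q^{\deg y_j})\,[F]=[\mathbf p(F/\mathfrak mF)]=[G\otimes_k(F/\mathfrak mF)].\tag{1.4}$$
The second equality comes from the filtration of the kernel of $G\to k$. The complex $F/\mathfrak mF$ lies in ${\rm thick}(\Pi)=\langle\Pi\rangle$, since this holds for $F=G\otimes\Pi$. So the right side of (1.4) is a multiple of $[G\otimes\Pi]$. The factors on the left become units in $\Lambda$, because $\prod_{j=1}^{n-1}(1-\zeta^j)=n$. QED.

## §2. The positive half.

*A. Standard modules.*

We use the presentation of $R_\nu$ in [19], passing to right modules by the anti-automorphism that fixes the generators. Thus $\deg x_r1_{\mathbf i}=2d_{i_r}$, and the center consists of the symmetric polynomials in the colored dots.

Suppose the colors $i=i_r$ and $j=i_{r+1}$ differ. Then $\tau_r$ interchanges $x_r$ and $x_{r+1}$, and
$$\tau_r^21_{\mathbf i}=\pm(x_r^{-c_{ij}}-x_{r+1}^{-c_{ji}})1_{\mathbf i}\ \text{ if }c_{ij}<0,\qquad\tau_r^21_{\mathbf i}=1_{\mathbf i}\ \text{ if }c_{ij}=0,\tag{2.1}$$
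where $c_{ij}=\alpha_i\cdot\alpha_j/d_i$. If the colors agree, then $\tau_r(x_r-x_{r+1})+1$ is an involution interchanging $x_r$ and $x_{r+1}$.

We need the following results on $\mathbf Z$-graded modules, from [3] and [17–20].

**(K1)** The algebra $R_\nu$ is Noetherian, finite over its center, and of finite global dimension. One has $\bigoplus K_0(R_\nu)=\mathbf f$. Induction $\circ$ and restriction are exact, preserve finitely generated projectives, and give the product and the twisted coproduct.

**(K2)** For each Kostant partition $\lambda=(m_\alpha)$ of $\nu$ there is a finitely generated module $\Delta(\lambda)$ of class $r_\lambda$. It is free of finite rank over its endomorphism ring
$$B_\lambda=\bigotimes_\alpha k[z_{\alpha,1},\dots,z_{\alpha,m_\alpha}]^{S_{m_\alpha}},\qquad\deg z_{\alpha,j}=2d_\alpha .$$
Up to shift, it is a $B_\lambda$-stable summand of the ordered product of the $\Delta(\alpha)^{\circ m_\alpha}$, where $z_{\alpha,j}$ acts on the $j$-th copy of $\Delta(\alpha)$.

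**(K3)** For a suitable total order on Kostant partitions, ${\rm Ext}^*(\Delta(\lambda),\Delta(\mu))=0$ for $\lambda>\mu$, and ${\rm Ext}^{>0}(\Delta(\lambda),\Delta(\lambda))=0$.

**(K4)** The simple modules $L(\lambda)$ are absolutely simple and are indexed, up to shift, by Kostant partitions. The module $\bar\Delta(\lambda)=k\otimes_{B_\lambda}\Delta(\lambda)$ has class $r_\lambda^*$. It contains $L(\lambda)$ once, and its other composition factors are shifts of $L(\mu)$ with $\mu<\lambda$. If $\lambda$ consists of $m$ copies of $\alpha$, then $\bar\Delta(\lambda)$ is a shift of $L(\alpha)^{\circ m}$.

**(K5)** All composition factors of $\Delta(\alpha)$ are shifts of $L(\alpha)$. If $\alpha=\beta+\gamma$ with $\beta,\gamma\neq0$, then at least one of ${\rm Res}_{\beta,\gamma}L(\alpha)$ and ${\rm Res}_{\gamma,\beta}L(\alpha)$ vanishes.

The last statement is cuspidality. If both restrictions were nonzero, $\beta$ would be a sum of roots smaller than $\alpha$ and also a sum of roots greater than $\alpha$, which convexity forbids.

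*B. The potential on a root module.*

Central elements act on $\Delta(\alpha)$ through ${\rm End}\,\Delta(\alpha)=k[z]$. The degree of $\pi_i$ is a positive multiple of $n$. Hence $W$ acts by a polynomial
$$w_\alpha(z)=\kappa_\alpha z^{\ell_\alpha}+(\text{higher powers of }z^{\ell_\alpha}),\tag{2.2}$$
where $\kappa_\alpha$ is a linear form in $(c_i)$.

**Lemma 2.1.** *None of the forms $\kappa_\alpha$ is zero.*

**Example 2.2.** Let $N$ be the order of $\zeta^2$. In type $A_2$ both dots act on $\Delta(\alpha_1+\alpha_2)=k[z]$ as $z$, so $w=(c_1+c_2)z^N$. In type $B_2$, with $\alpha_1$ short, they act as $z$ and $z^2$. For odd $N$ this gives $w=c_1z^N+c_2z^{2N}$. Such inhomogeneous potentials are the reason for grading by $\mathbf Z/n$.

*Proof of Lemma 2.1:* We may assume $\mathfrak g$ simple. Let $d=\max d_i$, let $N$ be the order of $\zeta^2$, and write $\alpha=\sum a_i\alpha_i$. We must find $i$ with $d_i\ell_i=d_\alpha\ell_\alpha$ such that $\pi_i$ is nonzero on $\Delta(\alpha)$.

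Let $\Omega$ be an algebraic closure of $k(z)$ and put $M=\Omega\otimes_{k[z]}\Delta(\alpha)$. This is a finite-dimensional ungraded module on which the center acts by scalars. So all joint generalized eigenspaces of the dots, on all $M1_{\mathbf i}$, give the same multiset of pairs (color $i$, eigenvalue $\varepsilon$). Define the *level* of such a pair to be $\varepsilon^{d/d_i}$.

We claim that all levels are equal. Suppose two neighboring strands of a nonzero eigenspace have different levels. Then the eigenspace with these strands interchanged is also nonzero. For different colors this holds because (2.1) is invertible on the eigenspace. For equal colors it follows from the involution above.

Now suppose several levels occur. We can move the strands of one level, of total weight $\beta$, either to the far left or to the far right. Then both ${\rm Res}_{\beta,\alpha-\beta}M$ and ${\rm Res}_{\alpha-\beta,\beta}M$ are nonzero, contrary to (K5). This proves the claim.

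The common level $\varrho$ is nonzero. Otherwise the central elements of positive degree would kill $\Delta(\alpha)$, which would then be finite-dimensional. There are now three cases.

a) If $d$ divides $N$, then $\ell_\beta=N/d_\beta$ for all $\beta$. The element $\pi_i$ acts by $a_i\varrho^{N/d}$, and any $i$ with $a_i\neq0$ will do.

b) If $d\nmid N$, then $\ell_\beta=N$ for all $\beta$. If $\alpha$ is long, its support contains a long simple root $\alpha_i$, and $\pi_i$ acts by $a_i\varrho^N\ne0$.

c) Let $d\nmid N$ and let $\alpha$ be short. Then $d\nmid a_i$ for some short $\alpha_i$, since otherwise $d$ would divide $\alpha\cdot\alpha/2$. The eigenvalues of color $i$ are $d$-th roots of $\varrho$. So $\pi_i$ acts by a nonzero multiple of a sum of $a_i$ roots of unity of order dividing $d$. As $d$ is prime and $d\nmid a_i$, this sum is nonzero. QED.

From now on we assume that *all $\kappa_\alpha$ are nonzero at $(c_i)$*. This is the condition mentioned after (0.1). In case a) it holds for $c_i=1$.

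By (K2), $W$ acts on $\Delta(\lambda)$ as
$$W_\lambda=\sum_\alpha\sum_{j=1}^{m_\alpha}w_\alpha(z_{\alpha,j})\in B_\lambda.\tag{2.3}$$

*C. The semiorthogonal decomposition.*

For $\Pi$ as in §1C, let $\mathcal C_\nu[\Pi]\subset MF(R_\nu\otimes\Pi,W)$ be the thick subcategory generated by the objects $\mathbf pL(\lambda)\otimes\Pi$. Thus $\mathcal C_\nu[k]=\mathcal C_\nu$. Let $\mathcal K_\lambda$ be the category of Lemma 1.4 for $(B_\lambda,W_\lambda,\Pi)$.

**Proposition 2.3.** *(a) The category $\mathcal C_\nu[\Pi]$ has a semiorthogonal decomposition with terms $\mathcal K_\lambda$. The generator $G\otimes\Pi$ of $\mathcal K_\lambda$ corresponds to $\mathbf p\bar\Delta(\lambda)\otimes\Pi$.*

*(b) If $\lambda$ is not restricted, then $\mathcal K_\lambda=0$ and $\mathbf p\bar\Delta(\lambda)=0$.*

*(c) The module $K_0(\mathcal C_\nu[\Pi])_\Lambda$ is spanned by the classes of $\mathbf p\bar\Delta(\lambda)\otimes\Pi$ with $\lambda$ restricted.*

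*Proof:* (a) By (2.3) we have exact functors
$$MF(B_\lambda\otimes\Pi,W_\lambda)\to MF(R_\nu\otimes\Pi,W),\qquad F\mapsto\mathbf p(F\otimes_{B_\lambda}\Delta(\lambda)).\tag{2.4}$$
The module underlying $F\otimes_{B_\lambda}\Delta(\lambda)$ is a summand of a sum of shifts of $\Pi\otimes\Delta(\lambda)$. Moreover,
$${\rm Ext}^*_{R_\nu\otimes\Pi}(\Pi\otimes\Delta(\lambda),-)={\rm Ext}^*_{R_\nu}(\Delta(\lambda),-),$$
and this functor commutes with direct sums. So (K2), (K3) and Lemma 1.1(b) show that the functors (2.4) are fully faithful, with semiorthogonal images.

Since $\Delta(\lambda)$ is free over $B_\lambda$, the kernel of $G\otimes_{B_\lambda}\Delta(\lambda)\to\bar\Delta(\lambda)$ has a finite filtration with contractible quotients. Hence (2.4) takes $G\otimes\Pi$ to $\mathbf p\bar\Delta(\lambda)\otimes\Pi$. By (K4), the $\mathbf p\bar\Delta(\lambda)$ and the $\mathbf pL(\lambda)$ generate the same triangulated category. This proves (a).

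(b) Suppose $m_\alpha\geq\ell_\alpha$. Then the elementary symmetric function of degree $\ell_\alpha$ in the $z_{\alpha,j}$ is one of the free generators of $B_\lambda$. By (0.2), (2.2) and (2.3), its coefficient in the linear part of $W_\lambda$ is $\pm\ell_\alpha\kappa_\alpha\neq0$. So Lemma 1.4(a) applies.

(c) If $\lambda$ is restricted, the generators of $B_\lambda$ have degrees $2jd_\alpha$ with $0<j<\ell_\alpha$. So Lemma 1.4(b) applies. QED.

All of this also applies to $R_\nu\otimes R_{\nu'}$ with either of the potentials $W\otimes1\pm1\otimes W$. Indeed, this algebra is Morita equivalent to a KLR algebra of $\mathfrak g\oplus\mathfrak g$, and the coefficients $(c,\pm c)$ satisfy our condition.

**Proof of Theorem 0.2:** The potential restricts to $W\otimes1+1\otimes W$ on $R_\nu\otimes R_{\nu'}\subset R_{\nu+\nu'}$. So restriction is defined on matrix factorizations. So is induction, with differential $\delta\otimes1+1\otimes\delta$ and the Koszul sign rule. By Lemma 1.2,
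$$\mathbf pM\circ\mathbf pM'\simeq\mathbf p(M\circ M'),\qquad{\rm Res}\,\mathbf pM\simeq\mathbf p\,{\rm Res}\,M\tag{2.5}$$
for finite-dimensional $\mathbf Z$-graded modules killed by $W$. Hence both operations preserve $\mathcal C^0$ and $\mathcal C$. The Hom spaces are finite-dimensional, because $Hot(X,\mathbf pL)=Hot(X,L)$ is so for finite $X$.

By (K4) and Proposition 2.3(b), the classes of the $\mathbf p\bar\Delta(\lambda)$ with $\lambda$ restricted span $K_0(\mathcal C^0)_{\mathbf Z[\zeta]}$. By Proposition 2.3(c) they also span $K_0(\mathcal C)_\Lambda$. The map $\chi$ takes them to the basis $r^*_\lambda$ of $u^+$. So they are bases, and $\chi$ gives both isomorphisms in (b). These respect product and coproduct by (K1) and (2.5).

In particular, $\mathcal K_\lambda\neq0$ for restricted $\lambda$. The object $\mathbf pL(\alpha)$ has class $r_\alpha^*$. Its $\ell_\alpha$-th power vanishes by (2.5), (K4) and Proposition 2.3(b). This completes (a).

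The Euler form is
$$\langle X,Y\rangle=\sum_{j\in\mathbf Z/n}\zeta^j\bigl(\dim Hot(q^jX,Y)-\dim Hot(q^jX,Y[1])\bigr).\tag{2.6}$$
Take $X$ finite and $Y=\mathbf pM$. Then (2.6) is the graded Euler characteristic of ${\rm Hom}_{R_\nu}(X,M)$. By [3], this is Lusztig's pairing of $\overline{\chi(X)}$ with $[M]\in\mathbf f^*$, evaluated at $\zeta$. On our basis the Gram matrix is triangular by semiorthogonality. Its diagonal entries are
$$\langle G,G\rangle=\prod_\alpha\prod_{j=1}^{m_\alpha}(1-\zeta^{-2jd_\alpha}),$$
which are units of $\Lambda$. QED.

**Proposition 2.4.** *Suppose that every $d_i$ divides the order of $\zeta^2$, as is automatic for simply laced $\mathfrak g$. Then $\mathcal C_\nu$ contains every finite matrix factorization.*

*Proof:* Projective modules have filtrations by standard modules [19]. By (K3), the traces of the projective covers of the $L(\lambda)$, taken in decreasing order, give a functorial filtration whose quotients are sums of shifts of a single $\Delta(\lambda)$. So a finite factorization is filtered by factorizations $F\otimes_{B_\lambda}\Delta(\lambda)$ with $F$ finite. It suffices to show that $F\in\mathcal K_\lambda$.

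Here $w_\alpha=\kappa_\alpha z^{\ell_\alpha}$. The derivative of the $\ell$-th power sum with respect to $e_j$ is $\pm\ell h_{\ell-j}$, where $h_j$ is the complete symmetric function. The quotient of $k[e_1,\dots,e_m]$ by these derivatives is the cohomology ring of $Gr(m,\ell-1)$, which is zero if $m\ge\ell$. So the derivatives of $W_\lambda$ generate an ideal containing powers $y_j^r$ of all the generators of $B_\lambda$.

Differentiating $\delta^2=W_\lambda$ shows that this ideal acts null-homotopically on $F$. Hence $F$ is a summand of its tensor product with the Koszul complex of the $y_j^r$, which is $\mathbf p(F/(y_j^r)F)$. Filtering by powers of $\mathfrak m$ puts this object in $\langle G\rangle$. QED.

## §3. The whole small quantum group.

*A. The potential on the Kac–Moody 2-category.*

Let $\mathfrak U$ be the graded 2-category of Khovanov–Lauda and Rouquier [3,4,22] attached to our KLR algebras. Its objects are the weights $\xi$, and its 1-morphisms are words in $E_i,F_i$. Its 2-morphisms are generated by upward dots, upward crossings, cups and caps. We use the following properties.

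**(U1)** The algebra $R_\nu$ acts on $\bigoplus E_{\mathbf i}$ and on $\bigoplus F_{\mathbf i}$, compatibly with concatenation. Dots slide along cups and caps, and crossings do so up to nonzero scalars. Dots and crossings slide through sideways crossings, up to nonzero scalars and terms that factor through shorter words. Every word is a summand of a sum of shifts of words $E_{\mathbf i}F_{\mathbf j}$ of no greater length.

**(U2)** The ring $\Pi={\rm End}(1_\xi)$ is a polynomial ring on bubbles of positive degree. Given two words with source $\xi$, choose for each matching of their endpoints a diagram with the least number of crossings, and choose a place for dots on each strand. These diagrams, with arbitrary numbers of dots, form a $\Pi$-basis of the space of 2-morphisms.

**(U3)** The Grothendieck ring of the additive Karoubi envelope of $\mathfrak U$ is $\dot{\mathbf U}$.

Here (U1) follows from the defining relations. Statements (U2) and (U3) were conjectured in [3] and are Theorem A of [21].

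For a word $b$, define $W_b\in{\rm End}(b)$ by
$$W_b=\sum_{\text{letters }E_i\text{ of }b}c_ix^{\ell_i}\ -\sum_{\text{letters }F_i\text{ of }b}c_ix^{\ell_i},\tag{3.1}$$
where $x$ is the dot on the letter in question. This expression is additive under concatenation. It commutes with upward dots and crossings, since (0.1) is central. It commutes with cups and caps, since dots slide and the two signs in (3.1) are opposite. Thus $W$ commutes with all 2-morphisms.

Fix weights $\xi,\eta$. A *type* is a pair $t=(\nu,\nu')$ with $\nu-\nu'=\eta-\xi$. Put $|t|={\rm ht}\,\nu+{\rm ht}\,\nu'$ and
$$R_t=R_\nu\otimes R_{\nu'},\qquad a_t=\bigoplus E_{\mathbf i}F_{\mathbf j}1_\xi,\qquad b_t=\bigoplus F_{\mathbf j}E_{\mathbf i}1_\xi ,$$
where $\mathbf i$ has weight $\nu$ and $\mathbf j$ has weight $\nu'$. The algebra $R_t$ acts on $a_t$ and $b_t$, and on both, (3.1) is $W\otimes1-1\otimes W$. We write $\mathcal C^0_t$ and $\mathcal C_t[\Pi]$ for the categories of §2 attached to this potential.

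Let $A$ be the graded category with objects $a_t$, and put $P(b)={\rm Hom}(-,b)$. By (U1), the finitely generated $\mathbf Z$-graded projective $A$-modules form the Karoubi envelope of $\mathfrak U(\xi,\eta)$. Since $W$ is additive, finite matrix factorizations can be composed horizontally. This composition is exact in each variable and extends to summands.

**Definition 3.1.** *The category $\mathcal U^0(\xi,\eta)\subset MF(A,W)$ is the triangulated subcategory generated by the objects $X\otimes_{R_t}P(a_t)$, for all $t$ and all $X\in\mathcal C_t^0$. Its closure under summands is $\mathcal U(\xi,\eta)$.*

For $X=\mathbf p(M\boxtimes M')$ this object is a composite $E(M)F(M')$. Here $E(M)$ and $F(M')$ are the resolutions of $M$ and $M'$, placed on upward and downward strands respectively. We must show that the categories of Definition 3.1 are closed under composition, and we must control the summands in $\mathcal U$.

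*B. The filtration by through strands.*

Let $s=t+(\beta,\beta)$, and let $b$ be $a_s$ or $b_s$. A *cup diagram* $a_t\to b$ is made in the following steps.

1. If $b=b_s$, carry all the $F$'s across all the $E$'s.
2. Insert nested cups of total weight $\beta$ between the $E$'s and the $F$'s.
3. Apply a standard basis element of $R_\beta$ to the upward ends of the cups.
4. Shuffle the new ends among the old ones, separately on the $E$ side and on the $F$ side.

*Cap diagrams* $a_s\to a_t$ are the mirror images of cup diagrams $a_t\to a_s$. Consider the products
$$(\text{cup diagram})\cdot(\text{basis element of }R_t)\cdot(\text{cap diagram}):\ a_{t'}\to a_t\to a_t\to b.\tag{3.2}$$
No two strands in (3.2) cross twice. As $t$ varies, every matching occurs exactly once with each distribution of dots. By (U2), these products form a $\Pi$-basis of ${\rm Hom}(a_{t'},b)$.

Let $J^h$ be the ideal spanned by the morphisms that factor through some $a_t$ with $|t|<h$. By (U1) it contains all morphisms that factor through words of length less than $h$. Put
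$$S_t=P(a_t)/J^{|t|}(-,a_t),$$
which is an $(R_t\otimes\Pi,A)$-bimodule. Let $T_t(b)\subset{\rm Hom}(a_t,b)/J^{|t|}$ be the right $R_t$-submodule generated by the cup diagrams.

**Lemma 3.2.** *Let $b$ be $a_s$ or $b_s$.*

*(a) The products (3.2) with $|t|<h$ form a $\Pi$-basis of $J^h(a_{t'},b)$.*

*(b) The space $T_t(b)$ is a $\mathbf Z$-graded $(R_s,R_t)$-bimodule, projective over $R_t$ and finitely generated over $R_s$. Composition gives an isomorphism of $(R_s,A)$-bimodules*
$$\bigoplus_{|t|=h}T_t(b)\otimes_{R_t}S_t\simeq J^{h+1}(-,b)/J^h(-,b).\tag{3.3}$$

*(c) The module $S_t$ has finite projective dimension. If an $A$-module $M$ vanishes on all $a_{t'}$ with $|t'|<|t|$, then ${\rm Hom}(S_t,M)=M(a_t)$ and ${\rm Ext}^{>0}(S_t,M)=0$.*

*Proof:* (a) Suppose this is known for $h$. Take $f:a_{t'}\to a_t$ and $g:a_t\to b$ with $|t|=h$, and expand both in the basis (3.2). Modulo $J^h$, the map $f$ is a $\Pi$-combination of terms $r\cdot(\text{cap})$, and $g$ is one of terms $(\text{cup})\cdot r'$, where $r,r'\in R_t$. So modulo $J^h$ the composite $gf$ is a combination of terms $(\text{cup})\cdot r'r\cdot(\text{cap})$. This gives the assertion for $h+1$.

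(b) By (a), $T_t(b)$ is a direct sum of shifts of right ideals $(1_{\mathbf i}\otimes1_{\mathbf j})R_t$, one for each cup diagram. So it is projective.

Consider the left $R_s$-module generated by the finitely many diagrams made by steps 1 and 2 alone. An element of $R_s$ applied to such a diagram is a sum of shuffles times elements of the parabolic subalgebra with factors $R_\nu,R_\beta,R_\beta,R_{\nu'}$. By (U1), the downward copy of $R_\beta$ slides along the cups into the upward copy. Also by (U1), the factor $R_\nu\otimes R_{\nu'}$ passes down to $R_t$ modulo $J^{|t|}$, and conversely. So this left module is exactly $T_t(b)$. Finally, the map (3.3) takes a $\Pi$-basis to a $\Pi$-basis by (a).

(c) By (3.3), the kernel of $P(a_t)\to S_t$ has a finite filtration by summands of sums of shifts of $S_{t'}$ with $|t'|<|t|$. By induction, this kernel has a finite resolution by summands of sums of shifts of $P(a_{t'})$ with $|t'|<|t|$. These have no nonzero maps to $M$. QED.

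We have $S_t(a_t)=R_t\otimes\Pi$, while $S_s(a_t)=0$ if $|s|\geq|t|$ and $s\ne t$. Lemmas 3.2(c) and 1.1(b) therefore show that the exact functors
$$\Sigma_t:MF(R_t\otimes\Pi,W)\to MF(A,W),\qquad Y\mapsto\mathbf p(Y\otimes_{R_t\otimes\Pi}S_t)\tag{3.4}$$
are fully faithful, with semiorthogonal images.

**Proposition 3.3.** *The category $\mathcal U^0(\xi,\eta)$ is generated, as a triangulated category, by the objects $\Sigma_t(Y\otimes\Pi)$ with $Y\in\mathcal C^0_t$. It contains $X\otimes_{R_s}P(b_s)$ for all $X\in\mathcal C_s^0$.*

*Proof:* Let $X$ be a factorization of Shamash type resolving a simple $\mathbf Z$-graded $R_s$-module $L$, and let $b$ be $a_s$ or $b_s$. Since $X$ is projective, (3.3) gives a finite filtration of $X\otimes_{R_s}P(b)$ with quotients
$$Y_t\otimes_{R_t}S_t,\qquad Y_t=X\otimes_{R_s}T_t(b),\qquad|t|\le|s|.\tag{3.5}$$
The left and right actions of $W$ on $T_t(b)$ agree, because $W$ commutes with all 2-morphisms. So $Y_t$ is a matrix factorization over $R_t$. It is of Shamash type, and in general it has infinite rank.

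The homology modules of $Y_t$ are ${\rm Tor}^{R_s}_i(L,T_t(b))$. They are $\mathbf Z$-graded. They are also finite-dimensional, since $L$ is finite-dimensional and $T_t(b)$ is finitely generated over the Noetherian ring $R_s$. By Lemma 1.2(b), $Y_t\in\mathcal C_t^0$. Thus $X\otimes_{R_s}P(b)$ lies in the triangulated category generated by the $\Sigma_t(\mathcal C^0_t\otimes\Pi)$.

For $b=a_s$ we have $T_s(b)=R_s$, so $Y_s=X$. The other terms of (3.5) have $|t|<|s|$. Induction on $|s|$ now shows that $\Sigma_s(X\otimes\Pi)\in\mathcal U^0(\xi,\eta)$. Both assertions follow. QED.

*C. The Grothendieck ring.*

**Proof of Theorem 0.3:** The categories $\mathcal U^0(\xi,\eta)$ are generated by the objects $E(L)F(L')$ with $L,L'$ simple. By (2.5) we have $E(L)E(L')\simeq E(L\circ L')$, and likewise for $F$. By Proposition 3.3, an object $F(L')E(L)$ lies in $\mathcal U^0$. Apply this to the middle two factors of a composite of two generators. It follows that $\mathcal U^0$ is closed under composition, and hence so is $\mathcal U$.

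By (K4) and Proposition 2.3(b), the module $K_0(\mathcal U^0)_{\mathbf Z[\zeta]}$ is spanned by the classes of
$$E(\bar\Delta(\lambda))\,F(\bar\Delta(\mu))\,1_\xi,\qquad\lambda,\mu\text{ restricted}.\tag{3.6}$$
By (U3), $\chi$ is a ring homomorphism to $\dot{\mathbf U}_{\mathbf Z[\zeta]}$. It takes (3.6) to $(r_\lambda^*)^+(r_\mu^*)^-1_\xi$. These elements form a basis of $\dot u$, by the triangular decomposition of $\dot{\mathbf U}$ [5, §23.2]. This gives the first isomorphism.

By (3.4) and Proposition 3.3, the category $\mathcal U(\xi,\eta)$ has a semiorthogonal decomposition with terms $\mathcal C_t[\Pi]$. Only finitely many of them are nonzero. By Proposition 2.3(c), the module $K_0(\mathcal U)_\Lambda$ is spanned by classes of objects of $\mathcal U^0$, hence by the classes (3.6). Objects of $\mathcal U$ are summands of finite factorizations, so $\chi$ is defined on $K_0(\mathcal U)$. It again takes a spanning set to a basis, which gives the second isomorphism. QED.

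## §4. Change of the ground ring.

Let $V$ be the exterior algebra on odd generators of degrees $1,\dots,n-1$, with zero differential. Its class is $v=\prod_{j=1}^{n-1}(1-q^j)$. This polynomial vanishes at the imprimitive $n$-th roots of unity and equals $n$ at the primitive ones. Hence
$$\bigl(\mathbf Z[q]/(q^n-1)\bigr)[v^{-1}]=\Lambda.\tag{4.1}$$
So it remains to invert $v$ compatibly with monoidal structures. For the analogous problem of inverting $2$, see Khovanov and Tian [27].

Let $\mathcal V$ be the rigid symmetric monoidal stable $\infty$-category of $\mathbf Z/n$-graded 2-periodic complexes with finite-dimensional homology. We work with small idempotent complete $\mathcal V$-linear stable $\infty$-categories, and $\otimes$ is their tensor product over $\mathcal V$. The Hom complexes of factorizations make $\mathcal C_\nu$ and $\mathcal U(\xi,\eta)$ into such categories. Induction, restriction and composition are $\mathcal V$-linear in each variable, since they are defined on Hom complexes.

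In this setting fully faithful functors are preserved by tensor products and by pushouts; for the latter see [26, §2]. They are also preserved by pushout products.

To see the last statement, take $\mathcal X\subset\mathcal Y$ and $\mathcal X'\subset\mathcal Y'$. They define commuting colocalizations $\Gamma,\Gamma'$ of ${\rm Ind}(\mathcal Y\otimes\mathcal Y')$. The Ind-completion of a pushout is the pullback along the right adjoints. So an ind-object of the source of the pushout product consists of $M\in{\rm Im}\,\Gamma$, $M'\in{\rm Im}\,\Gamma'$ and an identification $\Gamma'M\simeq\Gamma M'$. Its image is $M\sqcup_{\Gamma'M}M'$. Applying $\Gamma$ and $\Gamma'$ to the image recovers the original data, so the unit of the adjunction is invertible.

**Lemma 4.1.** *There is a monoidal $\mathcal V$-linear category $\mathcal B$ whose unit induces $K_0(\mathcal D)[v^{-1}]\simeq K_0(\mathcal D\otimes\mathcal B)$ for every $\mathcal D$.*

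*Proof:* Let $K$ denote nonconnective K-theory. Call $\mathcal Z$ *negligible* if $K(\mathcal D\otimes\mathcal Z)[v^{-1}]=0$ for all $\mathcal D$. A tensor product with a negligible factor is negligible.

We apply the mapping cylinder of [26] to the functor $V\otimes-$. Let $\mathcal M$ be the category of triples $(U,Y,f)$, where $U$ is a $\mathbf Z/n$-graded periodic complex with homology of countable dimension, $Y\in\mathcal V$, and $f:V\otimes U\to Y$. The functor
$$\iota:\mathcal V\to\mathcal M,\qquad U\mapsto(U,V\otimes U,{\rm id})$$
is fully faithful.

The subcategories $\{U=0\}$ and $\{Y=0\}$ form a semiorthogonal decomposition of $\mathcal M$. The second has countable sums, so by the Eilenberg swindle it contributes nothing to $K(\mathcal D\otimes\mathcal M)$. Thus projection to $Y$ identifies $K(\mathcal D\otimes\mathcal M)$ with $K(\mathcal D)$, and $\iota$ induces multiplication by $v$. It follows that $\mathcal M/\mathcal V$ is negligible and that $[\iota(k)]$ is divisible by $v$.

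Let $\mathcal B$ be the James construction on $\iota$, that is, the free associative algebra on $\mathcal M$ with unit $\iota$. It is the colimit of $\mathcal M^{\otimes S}$ over finite ordered sets $S$ and increasing injections. Bounding $|S|$ gives a filtration $\mathcal V=\mathcal B_0\to\mathcal B_1\to\cdots$ in which $\mathcal B_{r-1}\to\mathcal B_r$ is a pushout of the $r$-fold pushout product of $\iota$. This functor is therefore fully faithful, with negligible quotient $(\mathcal M/\mathcal V)^{\otimes r}$. Since $K$ is localizing and commutes with filtered colimits,
$$K(\mathcal D)[v^{-1}]\simeq K(\mathcal D\otimes\mathcal B)[v^{-1}].$$
Finally, the unit of $K_0(\mathcal B)$ is the image of $[\iota(k)]$. So $v$ is already invertible in the ring $K_0(\mathcal B)$, and hence on its module $K_0(\mathcal D\otimes\mathcal B)$. QED.

**Proof of Theorem 0.4:** Take the monoidal category $\bigoplus\mathcal C_\nu\otimes\mathcal B$ and the 2-category with Hom categories $\mathcal U(\xi,\eta)\otimes\mathcal B$, and pass to homotopy categories. By Lemma 4.1 and (4.1), their Grothendieck rings are $K_0(\mathcal C)_\Lambda$ and $K_0(\mathcal U)_\Lambda$. Theorems 0.2 and 0.3 identify these with $u^+_\Lambda$ and $\dot u_\Lambda$. QED.
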